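\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{conj}{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathsf D}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\dist}{dist}

\title{The analytic torsion of a space with curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Hodge theorem and a Cheeger--M\"uller theorem for the compact Alexandrov spaces that are oriented rational homology manifolds. We also prove Lott's conjecture on the first eigenvalue of the Laplacian on forms, and the continuity of the spectrum on forms under non collapsed convergence with curvature bounded below.
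\end{abstract}

\maketitle

\section{Introduction}

The theorem of Cheeger and M\"uller \cite{Che,Mul} identifies the analytic torsion of a closed manifold with its Reidemeister torsion. The question of which singularities it tolerates led Hartmann and Spreafico to compute the torsion of the cones $C_\alpha S^n$ over spheres \cite{HS1}. Answers are now known for isolated conical points \cite{Lud,HS2} and for certain wedges \cite{ARS}. All of them rely on a stratification, with a model metric near each stratum.

The cones $C_\alpha S^n$ are also among the simplest singular limits of manifolds with sectional curvature bounded below. A general limit of this kind is an Alexandrov space. It has a tangent cone at each point, but its singular points may be dense, and no model metric is available. To our knowledge, even the discreteness of the spectrum on forms was open for these spaces: Lott proved it under a local bi-Lipschitz hypothesis \cite{Lo2}. The corresponding problem for smooth manifolds is his conjecture \cite{Lo1} that a lower curvature bound, a lower volume bound and an upper diameter bound give a uniform spectral gap on forms. With two-sided curvature bounds this is due to Colbois and Courtois \cite{CC}.

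We work in a class $\mathcal S(n,L)$, defined in Section \ref{s2}. Its members are rational homology manifolds in which a small ball of radius $r$ has volume comparable with $r^n$ and contracts inside the ball of radius $Lr$. Let $\Delta_E^{(q)}$ be the Laplacian on $q$-forms with values in a flat unitary bundle $E$. We omit $E$ when it is the trivial line bundle.

\begin{theo}\label{t1}
Let $X\in\mathcal S(n,L)$. Then $\Delta_E^{(q)}$ has compact resolvent, and its kernel is canonically isomorphic to $H^q(X;E)$. The positive eigenvalues of $\Delta^{(q)}$ satisfy $\lambda^{(q)}_j\ge c\,j^{2/n}$, with $c=c(n,L)>0$.
\end{theo}

In this generality a single zeta function cannot be expected to continue to $s=0$. We therefore compare each bundle with the trivial one. For a quantity $a(E)$, put $a^\flat(E)=a(E)-\rk E\cdot a(\C)$. Following \cite{RS}, set
\begin{equation}\label{tor}
\log T^\flat(X;E)=\frac12\sum_q(-1)^q q\,\frac{d}{ds}\Big|_{s=0}\Big(\zeta(s,\Delta_E^{(q)})-\rk E\cdot\zeta(s,\Delta^{(q)})\Big).
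\end{equation}
Let $\tau(X;E)$ be the Reidemeister torsion, taken with orthonormal harmonic bases of the cohomology, and let $\log\tau^\flat=(\log\tau)^\flat$.

\begin{theo}\label{t2}
Let $X\in\mathcal S(n,L)$. The differences of zeta functions in \eqref{tor} are entire, and
\[
\log T^\flat(X;E)=\log\tau^\flat(X;E)
\]
for every flat unitary bundle $E$.
\end{theo}

Thus, whenever the individual torsions exist, the anomaly $\log T-\log\tau$ depends on $E$ only through its rank. The contribution of the tip of $C_\alpha S^2$ found in \cite{HS1} is such an anomaly.

Let $\mathcal A(n,D,v)$ be the class of compact $n$-dimensional Alexandrov spaces with curvature $\ge-1$, diameter $\le D$ and volume $\ge v>0$ that are oriented rational homology manifolds.

\begin{theo}\label{t3}
\begin{enumerate}
\item $\mathcal A(n,D,v)\subset\mathcal S(n,L)$ for some $L=L(n,D,v)$. Hence Theorems \ref{t1} and \ref{t2} hold for these spaces.
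\item Every closed connected Riemannian $n$-manifold with sectional curvature $\ge-1$, diameter $\le D$ and volume $\ge v$ satisfies $\lambda_j^{(q)}\ge c(n,D,v)\,j^{2/n}$ for all $q$ and $j$, with $c(n,D,v)>0$.
\item The class $\mathcal A(n,D,v)$ is closed under Gromov--Hausdorff limits, and every eigenvalue of every $\Delta^{(q)}$ is continuous on it.
\end{enumerate}
\end{theo}

Part (2) with $j=1$ is Lott's conjecture. Part (3) extends to all degrees, for these spaces, a theorem of Shioya on functions \cite{Shi}. Theorem \ref{t2} also applies to Lipschitz manifolds with bounded measurable metrics, whose Hodge theory is due to Teleman \cite{Tel}. By \cite{Sul}, it therefore covers every closed oriented topological manifold of dimension other than four. Unlike \cite{Lud,HS2,ARS}, we do not treat links with non spherical rational homology, nor the torsion of a single bundle.

The idea that volume bounds and linear contractibility force analytic inequalities is due to Semmes, who treated functions \cite{Sem}; see also \cite{BMW}. Our dual forms in Section \ref{s3} are analogous to the weights used for finite element projections in \cite{AG}. Lemma \ref{squeeze} is a determinant version of the squeezing principle of controlled topology \cite{Qui}. Lemma \ref{model} is Ranicki's construction \cite{Ran}, with estimates. The use of mapping cones to compare torsions goes back to \cite{BFK}.

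\section{Geometric setup}\label{s2}

\begin{defi}
Let $n\ge2$ and $L\ge2$. The class $\mathcal S(n,L)$ consists of the compact connected metric spaces $X$ of diameter at most $L$, given with an open set $X^*$ and a measurable Riemannian metric $g$ on $X^*$, such that:
\begin{itemize}
\item[(S1)] $X^*$ is locally bi-Lipschitz homeomorphic to $\R^n$, and $g$ is locally comparable with the Euclidean metric in these charts. Moreover $\mathcal H^{n-1}(X\setminus X^*)=0$, and $|df|_g\le L\Lip f$ for Lipschitz functions $f$ on $X$.
\item[(S2)] $L^{-1}r^n\le\Vol_g B(x,r)\le Lr^n$ for $0<r\le1$.
\item[(S3)] $B(x,r)$ contracts to a point in $B(x,Lr)$ for $0<r\le1/L$.
\item[(S4)] $X$ is an oriented rational homology $n$-manifold.
\end{itemize}
\end{defi}

Until Section \ref{s6}, we fix $X\in\mathcal S(n,L)$. The positive constants $c,C$ depend only on $n$ and $L$, unless we say otherwise.

By (S2), a ball of radius $r$ contains at most $C(r/t)^n$ points at mutual distance $\ge t$, for $t\le r$. By (S2) and (S3), $X$ is finite dimensional and locally contractible, so it is an ANR. We use (S4) through Poincar\'e duality \cite[Ch.~V]{Bre}: for open sets $O$, naturally under inclusions,
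\begin{equation}\label{pd}
H^k_c(O;\R)\cong H_{n-k}(O;\R).
\end{equation}
By (S1), $X\setminus X^*$ has topological dimension at most $n-2$. Hence $H^n_c(X^*;\Z)\cong H^n(X;\Z)$. It follows that the oriented manifold $X^*$ is connected. So $H^n(X;\Z)\cong\Z$, and a generator comes from any chart.

Let $\LL^q$ be the span of the forms $f_0\,df_1\wedge\dots\wedge df_q$, with $f_i$ Lipschitz on $X$. It is dense in the space $\Omega^q$ of $L^2$ forms. Stokes' formula $\int d\alpha=0$ holds for $\alpha\in\LL^{n-1}$. Indeed, cover $X\setminus X^*$ by finitely many balls with $\sum r_j^{n-1}$ small. The associated cutoff $\chi$ has compact support in $X^*$ and $\int(|d\chi|+|1-\chi|)\le C\sum r_j^{n-1}$, while $\int d(\chi\alpha)=0$.

For $u\in\Omega^q$ and $u'\in\Omega^{q+1}$, we write $du=u'$ if
\[
\int u'\wedge\alpha=(-1)^{q+1}\int u\wedge d\alpha\qquad\text{for all }\alpha\in\LL^{n-q-1}.
\]
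This operator is closed, extends $d$ on $\LL$, satisfies $d^2=0$, and obeys the Leibniz rule with Lipschitz functions. We will see that it is the closure of $d|_\LL$. Put $\DD=d+d^*$ and $\Delta=\DD^2$. Local flat trivializations give the twisted operators $d_E,\DD_E,\Delta_E$.

A \emph{finite module} is a finite dimensional Hilbert space with an orthogonal decomposition $F=\bigoplus_{x\in X}F_x$. Its twist is $F_E=\bigoplus F_x\otimes E_x$. An operator between finite modules, spaces of forms, or sums of these has \emph{propagation} $\le\rho$ if it enlarges supports by at most $\rho$.

By (S3), there is $\epsilon_0=\epsilon_0(L)>0$ such that flat bundles have a canonical parallel transport between points at distance $\le\epsilon_0$. It is transitive on sets of diameter $\le\epsilon_0$. Let $A$ have propagation $\le\epsilon_0/4$. Partition $X$ into at most $C$ Borel sets of diameter $\le\epsilon_0/4$, and tensor each block of $A$ with parallel transport. This defines $A_E$, with
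\begin{equation}\label{twist}
\|A_E\|\le C\|A\|,\qquad \Tr A_E=\rk E\cdot\Tr A,
\end{equation}
the latter when $A$ is trace class. Twisting preserves adjoints, products of total propagation $\le\epsilon_0/4$, and local identities involving $d$.

For a finite dimensional complex $G$ with inner products, put
\[
\log T(G)=-\tfrac12\sum(-1)^qq\log\det{}'\Delta_G^{(q)}.
\]
Suppose that $f$ identifies $H^*(G)$ with the cohomology of a complex with inner products. We denote by $\tau(G,f)$ the torsion of $G$ \cite{Mil} in orthonormal bases, with the cohomology normed through $f$. It is normalized to equal $T(G)$ when $f$ is an isometry for the harmonic norms.

Let $I^\infty$ be the Hilbert cube. Since $X$ is a compact ANR, the theorems of Edwards and Chapman \cite{Cha} give a finite polyhedron $K_0$ and a homeomorphism $K_0\times I^\infty\cong X\times I^\infty$. The resulting simple homotopy type is independent of the choices. We define $\tau(X;E)$ as the torsion of $C^*(K_0;E)$, with the $L^2$ norm that Theorem \ref{t1} gives on $H^*(X;E)$. If $X$ is triangulated, this is the usual torsion.

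\section{The spectrum of the Laplacian on forms}\label{s3}

The aim of this section is a homotopy formula, with uniform bounds, at every scale. We begin with its topological input.

For $t>0$, choose a maximal $t$-separated set $A_t\subset X$. Fix a smooth function $\psi\ge0$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Normalizing the functions $\psi(\dist(a,\cdot)/t)$ gives a partition of unity $\{\phi_a\}_{a\in A_t}$, with $\Lip\phi_a\le C/t$ and bounded overlap.

Let $C^k$ be the span of the functions $f_0(x_0)\cdots f_k(x_k)$ on $X^{k+1}$, with $f_i$ Lipschitz, and let $C^{-1}=0$. Let $\delta$ be the Alexander--Spanier coboundary. Denote by $\|\cdot\|_r$ the projective tensor norm defined by $\sup|f|+r\Lip f$. The map
\[
\omega:C^k\to\LL^k,\qquad \omega(f_0\otimes\dots\otimes f_k)=f_0\,df_1\wedge\dots\wedge df_k,
\]
satisfies $\omega\delta=d\omega$ and $|\omega(z)|\le Cr^{-k}\|z\|_r$. The form $\omega(z)$ is the antisymmetrized mixed derivative of $z$ on the diagonal, so it depends only on the germ of $z$ there.

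A tuple of points is \emph{$t$-small} if its diameter is at most $t$. We call $z\in C^k$ \emph{$\theta$-localized at $(x,r)$} if $\|z\|_r\le1/\theta$ and $z$ vanishes on the $\theta r$-small tuples not contained in $B(x,r/\theta)$.

\begin{lem}\label{cochains}
{\rm(a)} There is $\theta=\theta(n,L)>0$ such that, for all $x$ and all $r\le\theta$, some $z\in C^n$ is $\theta$-localized at $(x,r)$, is a cocycle on $\theta r$-small tuples, and has $\int\omega(z)=1$.

{\rm(b)} For each $\theta\in(0,1)$ there is $\theta'=\theta'(n,L,\theta)>0$ with the following property. Let $r\le\theta'$ and $0\le k\le n$. Let $z\in C^k$ be $\theta$-localized at $(x,r)$ and a cocycle on $\theta r$-small tuples. If $k=n$, assume $\int\omega(z)=0$. Then $z=\delta z'$ on $\theta'r$-small tuples, for some $z'\in C^{k-1}$ that is $\theta'$-localized at $(x,r)$.
\end{lem}

\begin{proof}
\emph{Step 1: three operators.} Let $t$ be small, and let $\mathcal N$ be the complex of $5t$-small ordered tuples of $A_t$. Using (S3) and induction on the dimension, fill each tuple of dimension $\le n+1$ by a singular simplex with those vertices and of diameter $\le Ct$, compatibly with faces. This gives a chain map $\Psi$. For a cochain $y$ on $\mathcal N$ and for $z\in C^k$, put
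\begin{align*}
Sy(x_0,\dots,x_k)&=\sum_a y(a_0,\dots,a_k)\,\phi_{a_0}(x_0)\cdots\phi_{a_k}(x_k),\\
Pz(x_0,\dots,x_{k-1})&=\sum_{i=0}^{k-1}(-1)^i\sum_a z(x_0,\dots,x_i,a_i,\dots,a_{k-1})\prod_{j=i}^{k-1}\phi_{a_j}(x_j).
\end{align*}
On $t$-small tuples we have $\delta S=S\delta$ and
\begin{equation}\label{prism}
S(z|_{\mathcal N})-z=\delta Pz+P\delta z.
\end{equation}
This is the usual prism identity, averaged over the points $a_j$. With $\tilde f=\sum f(a)\phi_a$, the terms of $P(f_0\otimes\dots\otimes f_k)$ are
$\pm f_0\otimes\dots\otimes f_i\tilde f_{i+1}\otimes\tilde f_{i+2}\otimes\dots\otimes\tilde f_k$.
Hence $\|Pz\|_r\le C(r/t)^k\|z\|_r$ for $t\le r$.

Suppose that $z$ is a cocycle on $\rho$-small tuples, with $Ct<\rho$. Evaluation on vertices gives a cocycle $z^s$ on the singular simplices of diameter $<\rho$. These simplices compute singular cohomology, and $z^s\Psi=z|_{\mathcal N}$. If $z^s=\delta y^s$, then $y=y^s\Psi$ solves $\delta y=z|_{\mathcal N}$. For any solution $y$ of this equation, \eqref{prism} gives
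\begin{equation}\label{prim}
z=\delta(Sy-Pz)\quad\text{on $t$-small tuples}.
\end{equation}

\emph{Step 2: the integral.} Let $z\in C^n$ be a cocycle near the diagonal. By \eqref{prim} and Stokes' formula, $\int\omega(z)$ depends only on the class of $z$ in $H^n(X;\R)$. In an oriented chart containing the closed unit cube, let $f_i$ be the $i$-th coordinate truncated to $[0,1]$. The cup product $\delta f_1\cup\dots\cup\delta f_n$, multiplied by a cutoff equal to $1$ near the cube, represents the integral generator. Its form is $df_1\wedge\dots\wedge df_n$, which has integral $1$. Therefore $\int\omega$ is the isomorphism $H^n(X;\R)\to\R$ that carries integral classes onto $\Z$.

\emph{Step 3: proof of} (b). Take $t=c\theta r$. The cocycle $z^s$ defines a class in $H^k_c(B')$, where $B'=B(x,2r/\theta)$. Let $B''=B(x,2Lr/\theta)$. By \eqref{pd} and (S3), the image of this class in $H^k_c(B'')$ vanishes if $k<n$. For $k=n$ it vanishes too, because $H_0(B')\to H_0(B'')$ kills the classes of total weight zero.

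We can thus choose $y^s$ vanishing on the simplices that miss $\overline{B''}$. Then $y$ vanishes on the tuples not contained in $B(x,3Lr/\theta)$. On cochains with this support, $\delta y=z|_{\mathcal N}$ is a linear system with integer coefficients. Its size and its coefficients are bounded in terms of $n,L,\theta$. Being solvable, it has a solution with $\sup|y|\le C(n,L,\theta)\sup|z|$. For this solution, $z'=Sy-Pz$ has the required support and norm.

\emph{Step 4: proof of} (a). Take $t=cr$, and let $\nu:X\to A_t$ be a nearest point map. For a cocycle $y$ on $\mathcal N$, the prism identity shows that $Sy$ and $y\circ\nu$ have the same class. So $\int\omega(Sy)\in\Z$ when $y$ is integer valued.

The ball $B(x,r)$ contains a chart. Hence the generator of $H^n(X;\Z)$ is represented by an integer singular cocycle $y^s$ that vanishes on the simplices missing $B(x,r)$. On $t$-small singular chains, the map that applies $\nu$ to the vertices and then applies $\Psi$ is chain homotopic to the inclusion, by (S3). Thus $y=y^s\Psi$ has $\int\omega(Sy)=1$, and it is supported on tuples in $B(x,2r)$.

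The cocycles with this support form the kernel of an integer matrix of bounded size and bounded entries. This kernel is spanned by integer vectors with bounded entries. For one of these vectors $y'$, the number $m=\int\omega(Sy')$ is a nonzero integer. Take $z=Sy'/m$.
\end{proof}

Put $r_k=2^{-k}$. Let $N_k$ be the complex of cochains on the ordered tuples $(a_0,\dots,a_q)$ of $A_{r_k}$ for which the supports of the $\phi_{a_i}$ have a common point. Place each tuple at its first vertex, and norm $N_k^q$ by $r_k^{n/2-q}$ times the $\ell^2$ norm. The Whitney map
\[
w_k(y)=\sum y(a_0,\dots,a_q)\,\phi_{a_0}\,d\phi_{a_1}\wedge\dots\wedge d\phi_{a_q}
\]
is a cochain map $N_k\to\LL$. In degrees $\le n$ we have $\dim N_k\le Cr_k^{-n}$, $\|w_k\|\le C$ and $\|\delta\|\le C/r_k$.

\begin{lem}\label{homotopy}
For $k\ge k_0(n,L)$ there are a cochain map $\ell_k:\Omega\to N_k$ and an operator $H_k$ of degree $-1$ preserving $\dom d$. Both have propagation $\le Cr_k$, and
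\begin{equation}\label{hom}
1=w_k\ell_k+dH_k+H_kd\quad\text{on }\dom d,\qquad\|\ell_k\|\le C,\qquad\|H_k\|\le Cr_k.
\end{equation}
Moreover, $\LL$ is a core for $d$.
\end{lem}

\begin{proof}
Consider, for all large $k$, the ordered tuples $\sigma$ in $A_{r_k}\sqcup A_{r_{k+1}}$ whose supports have a common point. The level of $\sigma$ is the least index of its vertices. For $\sigma$ of dimension $p\le n+1$ and level $k$, we construct $z_\sigma\in C^{n-p}$, $\theta_p$-localized at $(a_0,r_k)$, by induction on $p$. For $p=0$ we use Lemma \ref{cochains}(a). For $p>0$, Lemma \ref{cochains}(b) solves
\[
\delta z_\sigma=(-1)^p\sum_i(-1)^iz_{\partial_i\sigma}\quad\text{on $\theta_pr_k$-small tuples}.
\]
Indeed, the right side is a localized cocycle, and its integral is zero when $p=1$. There are only $n+1$ steps, so the $\theta_p$ and $k_0$ depend only on $n$ and $L$.

For a $p$-form $u$, put $(\ell u)(\sigma)=\int u\wedge\omega(z_\sigma)$. The definition of $d$ gives $\ell d=\delta\ell$. Let $\ell_k$ be the restriction of $\ell$ to the tuples of $A_{r_k}$, and put $\pi_k=w_k\ell_k$.

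On $X\times[0,1]$, consider the partition of unity formed by the $(1-s)\phi_a$, $a\in A_{r_k}$, and the $s\phi_b$, $b\in A_{r_{k+1}}$. Apply its Whitney map to $\ell u$, and integrate over $s$. This gives $h_ku\in\LL$, with
\[
\pi_{k+1}-\pi_k=dh_k+h_kd.
\]
We have $|\omega(z_\sigma)|\le Cr_k^{p-n}$. So the kernels of $\pi_k$ and $h_k$ are bounded by $Cr_k^{-n}$ and $Cr_k^{1-n}$ respectively, and they vanish at distance $>Cr_k$ from the diagonal. By (S2) and Schur's test, $\|\ell_k\|,\|\pi_k\|\le C$ and $\|h_k\|\le Cr_k$. Likewise $\|[\pi_k,f]\|\le Cr_k\Lip f$.

Let $\pi$ be a limit point of $\pi_k$ in the weak operator topology. It commutes with Lipschitz functions. It commutes with $d$, whose graph is weakly closed. It fixes the function $1$, because $\int\omega(z_a)=1$. Since
\[
\pi(f_0\,df_1\wedge\dots\wedge df_q)=f_0\,d\pi(f_1\,df_2\wedge\dots\wedge df_q),
\]
induction gives $\pi=1$ on $\LL$, and so everywhere. Hence $\pi_k\to1$ weakly.

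Put $H_k=\sum_{j\ge k}h_j$. Summing the homotopies and using again that the graph of $d$ is weakly closed, we get \eqref{hom}. Finally, for $u\in\dom d$, the forms $\pi_ku\in\LL$ converge to $u$ weakly in the graph norm. So $\LL$ is a core.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Increase $k_0$ so that \eqref{hom} can be twisted by $E$. If $u\in\dom\DD_E$ and $\ell_ku=0$, then
\[
\|u\|^2=(H_ku,d^*u)+(H_kdu,u)\le Cr_k\|u\|\,\|\DD_Eu\|.
\]
So $\ell_k$ is injective on the spectral subspace of $\Delta_E$ for $[0,c\,r_k^{-2}]$. Hence the spectrum is discrete, and
\begin{equation}\label{weyl}
\#\{\text{eigenvalues of }\Delta_E\text{ that are}\le\lambda\}\le C\rk E\,(1+\lambda)^{n/2}.
\end{equation}

The forms that lie locally in $\dom d$ make a complex of fine sheaves. Let $u$ be closed near $x$. For large $k$ we have $u=w_k\ell_ku+dH_ku$ near $x$. Close to $x$, only the vertices $a$ with $x\in\operatorname{supp}\phi_a$ contribute. They span a full simplex, on which $\ell_ku$ is a cocycle. Thus $u$ is exact near $x$ if its degree is positive, and constant near $x$ otherwise. The complex is therefore a resolution of $E$, and $\ker\Delta_E\cong H^*(X;E)$.

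Now let $E$ be trivial and $k=k_0$. If $u$ is exact, then $\ell_ku$ is a coboundary in $N_k$. In degrees $\le n$, the differential of $N_k$ is an integer matrix of bounded size and bounded entries. So $\ell_ku=\delta y$ with $\|y\|\le C\|u\|$. By \eqref{hom},
\[
u=d(w_ky+H_ku),\qquad\|w_ky+H_ku\|\le C\|u\|.
\]
Thus all positive eigenvalues are at least $c$. Together with \eqref{weyl}, this gives $\lambda_j^{(q)}\ge cj^{2/n}$.
\end{proof}

\begin{lem}\label{heat}
For $0<t\le1$, $|\Tr^\flat e^{-t\Delta_E^{(q)}}|\le C\rk E\,e^{-c/t}$.
\end{lem}

\begin{proof}
We have $\|[\DD,f]\|\le L\Lip f$. By the usual energy estimate, $e^{i\xi\DD}$ has propagation $\le L|\xi|$, and $e^{i\xi\DD_E}=(e^{i\xi\DD})_E$ for $|\xi|\le c$. Cutting off the Fourier transform, write $e^{-tx^2}=f_t(x)+g_t(x)$. Here $f_t$ is an even Schwartz function with $\hat f_t$ supported in $[-c,c]$, and $|g_t(x)|\le Ce^{-c/t}(1+|x|)^{-n-1}$. The term $f_t$ contributes zero by \eqref{twist}. The term $g_t$ is bounded by \eqref{weyl}.
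\end{proof}

By the Mellin transform, the differences in \eqref{tor} are entire. It is convenient to express their derivatives as limits. Put
\[
\eta_\varepsilon(\lambda)=\int_\varepsilon^\infty e^{-t\lambda}\frac{dt}t\quad(\lambda>0),\qquad\eta_\varepsilon(0)=-\log\varepsilon-\gamma,
\]
where $\gamma$ is Euler's constant. For a complex $\CC$ with trace class heat operators, put
\[
\Theta_\varepsilon(\CC)=\frac12\sum_q(-1)^qq\Tr\eta_\varepsilon(\Delta_\CC^{(q)}).
\]
Lemma \ref{heat} then gives $\log T^\flat(X;E)=\lim_{\varepsilon\to0}\Theta^\flat_\varepsilon(\Omega_E)$.

\section{Determinants for some class of finite complexes}\label{s4}

We prove here the algebraic estimate needed for the torsion. The data depend on a parameter $r\to0$. Determinants of maps between subspaces are taken with the induced inner products.

\begin{lem}\label{tame}
Let $F$ be a finite module of dimension $\le Cr^{-n}$. Let $p$ be an idempotent and $W$ an automorphism of $F$. Suppose that $p,W,W^{-1}$ have norm $\le C$ and propagation $\le Cr$. Then the function $\beta(V)=\log|\det(W_V|_{\im p_V})|$ of a flat unitary bundle $V$ satisfies $|\beta^\flat(V)|\le C\rk V\,e^{-c/r}$.
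\end{lem}

\begin{proof}
Put $A=(Wp)^*Wp+(1-p)^*(1-p)$ and $B=p^*p+(1-p)^*(1-p)$. Then $2\beta(V)=\log\det A_V-\log\det B_V$. The spectrum of $A_V$ lies in a fixed interval $[1/b,b]$, so
\[
\log\det A_V=\dim F_V\,\log b-\sum_{j\ge1}\frac1j\Tr(1-A_V/b)^j.
\]
By \eqref{twist}, the terms with $j\le c/r$ do not contribute to $(\log\det A)^\flat$. The other terms form the tail of a geometric series. The same applies to $B$.
\end{proof}

Now consider a finite module $F=F^0\oplus F^1$, with $\dim F^0\le Cr^{-n}$, and operators $p,p',U,U'$ on $F$ of propagation $\le Cr$. We assume:
\begin{itemize}
\item $p$ and $p'$ are idempotents preserving $F^0$ and $F^1$. They have norm $\le C$ on $F^0$, and are orthogonal projections of propagation zero on $F^1$.
\item $U=p'Up$, $U'=pU'p'$, $U'U=p$ and $UU'=p'$.
\end{itemize}
No bound is assumed on $\dim F^1$, $\|U\|$ or $\|U'\|$. Put
\[
\varphi(V)=\log|\det(U_V:\im p_V\to\im p'_V)|,
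\]
and extend $\varphi$ additively to formal differences of bundles. Products of bundles denote tensor products.

\begin{lem}\label{squeeze}
There is $m=m(n,L)$ with the following property. For all flat unitary bundles $E$ and $V$, with $E'$ the trivial bundle of rank $\rk E$,
\[
\varphi\big(V(E-E')^{m+1}\big)\to0\qquad\text{as }r\to0.
\]
\end{lem}

\begin{proof}
Constants may depend on $E$ in this proof. Cover $X$ by balls $B_1,\dots,B_m$ of radius $\epsilon_0/6$. Call the data \emph{trivial over $Y$} if $p,p',U,U'$ have the same block $(x,y)$ whenever $x$ or $y$ lies in $Y$. We describe a step that enlarges such a set $Y$ by the ball $B_i$.

Let $J:F_E\to F_{E'}$ be given by a flat unitary trivialization of $E$ over $3B_i$, and let it be zero elsewhere. Write
\[
M(a,b)=\begin{pmatrix}1&a\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-b&1\end{pmatrix}\begin{pmatrix}1&a\\0&1\end{pmatrix}.
\]
This matrix has determinant one. It equals $\left(\begin{smallmatrix}0&a\\-b&0\end{smallmatrix}\right)$ where $a$ and $b$ are inverse to each other. Omitting the twisting subscripts inside $M$, define
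\begin{align*}
W&=M\big(pJ^*p+(1-p)J^*(1-p),\ pJp+(1-p)J(1-p)\big)&&\text{on }F_E\oplus F_{E'},\\
\Lambda&=M(U'J^*p',\ p'JU)&&\text{on }\im p_E\oplus\im p'_{E'}.
\end{align*}
The new data, on $F_E\oplus F_{E'}$, are
\[
\tilde p=p_E\oplus p'_{E'},\qquad\tilde p'=W(p'_E\oplus p_{E'})W^{-1},\qquad\tilde U=W(U_E\oplus U'_{E'})\Lambda^{-1}\tilde p,
\]
and the inverse $\tilde U'$ of $\tilde U$. On $F^1_E\oplus F^1_{E'}$ the operator $W$ is unitary of propagation zero. On $F^0_E\oplus F^0_{E'}$ the operators $W^{\pm1}$ are bounded. So the new data satisfy our assumptions.

The operator $W$ commutes with $p_E\oplus p_{E'}$. At the points whose $Cr$-ball lies in $Y$, the operator $\Lambda$ is the restriction of $W$. Hence the new data are trivial there. At the points whose $Cr$-ball lies in $3B_i$, we identify $E$ with $E'$ by $J$ and find
\[
W=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad\Lambda=\begin{pmatrix}0&U'\\-U&0\end{pmatrix}=W(U\oplus U').
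\]
So the new data are trivial there too. Since $\det\Lambda_V=1$, the new function is
\[
\tilde\varphi(V)=\varphi\big(V(E-E')\big)+\beta_i(V),
\]
where $\beta_i(V)$ is the logarithm of $|\det W_V|$ on the image of $(p'_E\oplus p_{E'})_V$. The part $F^1$ contributes zero to $\beta_i$. Hence Lemma \ref{tame} applies to $\beta_i$.

Perform this step for $i=1,\dots,m$. Each step shrinks the sets already obtained by at most $Cr$. For small $r$ the final data are trivial over $X$, so their determinant is one. Thus
\[
\varphi\big(V(E-E')^m\big)=-\sum_{i=1}^m\beta_i\big(V(E-E')^{m-i}\big).
\]
Replace $V$ by $V(E-E')$. All the arguments on the right then have virtual rank zero, so $\beta_i=\beta_i^\flat$ on them. They tend to zero by Lemma \ref{tame}.
\end{proof}

\section{The analytic torsion}\label{s5}

We first replace the de Rham complex by a finite complex, with an exponentially small error in the torsion. We then compare this complex with a polyhedron. Let $r=r_k$ be small, and drop the index $k$ from \eqref{hom}.

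\begin{lem}\label{model}
There is a complex $(\CC,\partial)$ with $\CC^q=\Omega^q\oplus F^q$, $-1\le q\le n$, containing $\Omega$ as a subcomplex, where $F$ is a finite module of dimension $\le Cr^{-n}$. There is also an operator $h$ of degree $-1$ such that
\[
\partial h+h\partial=1\ \text{ in degrees}\ge0,\qquad\|\partial|_F\|\le C/r,\qquad\|h\|\le Cr.
\]
Both $\partial$ and $h$ have propagation $\le Cr$.
\end{lem}

\begin{proof}
Put $F^n=0$ and $F^{j-1}=N^j\oplus F^j$. Let $b_j=\ell\oplus1:\CC^j\to F^{j-1}$, and extend $H$ by zero on $F$. We use descending induction on $j$. Suppose that $\partial$ is defined in degrees $\ge j$, and that $h$ is defined and satisfies $\partial h+h\partial=1$ in degrees $>j$. Suppose also that on $\CC^j$
\[
1-h\partial-dH=a_jb_j,\qquad\|a_j\|+r\|\partial a_j\|\le C,
\]
where $a_j:F^{j-1}\to\dom\partial$ has propagation $\le Cr$. For $j=n$, this is \eqref{hom} with $a_n=w$.

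Since $\partial h\partial=\partial$ on $\CC^j$, we have $\partial a_jb_j=0$. Replacing $a_j$ by $(1-h\partial)a_j$, we may thus assume $\partial a_j=0$. Define
\[
\partial=a_j/r\ \text{ on }F^{j-1},\qquad h=H+rb_j\ \text{ on }\CC^j.
\]
Then $\partial h+h\partial=1$ on $\CC^j$. By \eqref{hom} and $\ell d=\delta\ell$, the hypothesis holds in degree $j-1$ with
\[
a_{j-1}(y,x)=wy-r(\delta y,0)+x-ha_jx/r,\qquad y\in N^{j-1},\ x\in F^{j-1}.
\]
The bound on $\partial a_{j-1}$ follows from $dw=w\delta$ and $\partial ha_j=a_j$.
\end{proof}

On $F^{-1}$, the operator $p_0=1-h\partial$ is an idempotent onto $\ker\partial$. It has norm $\le C$ and propagation $\le Cr$. Adjoin $\im p_0$ to $\CC$ in degree $-2$, with the inclusion as differential. The resulting complex $\hat\CC$ has a contraction of propagation $\le Cr$. It is the cone of a cochain map $f:G\to\Omega$, where $G^{-1}=\im p_0$ and $G^q=F^{q-1}$ for $q\ge0$. Hence $f$ has a homotopy inverse $f'$, such that $f'$ and the homotopies have propagation $\le Cr$. All these objects can be twisted.

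\begin{lem}\label{small}
For every flat unitary bundle $V$,
\[
|\log T^\flat(X;V)-\log\tau^\flat(G_V,f_V)|\le C\rk V\,e^{-c/r}.
\]
\end{lem}

\begin{proof}
By \eqref{twist}, $\dim\im(p_0)_V=\rk V\dim\im p_0$. By the formula in Appendix A, the difference to be estimated is therefore $\lim\Theta_\varepsilon^\flat(\hat\CC_V)$. The spectrum of $\hat\CC_V$ is obtained from that of $\CC_V$ by replacing the kernel with eigenvalues $1$. Their multiplicity is proportional to $\rk V$. So the difference equals
\begin{equation}\label{int}
\frac12\sum_q(-1)^qq\int_0^\infty\Tr^\flat e^{-t\Delta^{(q)}_{\CC_V}}\,\frac{dt}t,
\end{equation}
and the kernel does not contribute to $\Tr^\flat$.

Write $\partial+\partial^*=\DD_0+B$, where $\DD_0=\DD\oplus0$. The operator $B$ has norm $\le C/r$, rank $\le Cr^{-n}$ and propagation $\le Cr$. As in the proof of Theorem \ref{t1}, the bound $\|h_V\|\le Cr$ shows that the positive eigenvalues of $\CC_V$ are at least $c/r^2$. By \eqref{weyl}, the number of eigenvalues $\le\lambda$ is at most $C\rk V(r^{-n}+\lambda^{n/2})$. Hence the part $t\ge r$ of \eqref{int} is $O(\rk V\,e^{-c/r})$.

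For $t\le r$, consider the Dyson series of
\[
R_V(\xi)=e^{i\xi(\DD_0+B)_V}-e^{i\xi(\DD_0)_V}.
\]
Its term of order $j\ge1$ in $B$ has propagation $\le L|\xi|+Cjr$, and trace norm at most $C\rk V\,r^{-n}(C|\xi|/r)^j/j!$. For $|\xi|\le c$ and $j\le c/r$, it is the twist of the corresponding term of $R_\C$. Its $\Tr^\flat$ then vanishes in each degree. Summing the other terms, and decreasing the bound on $|\xi|$, we get in each degree
\[
|\Tr^\flat R_V(\xi)|\le C\rk V\,|\xi|\,e^{-c/r}\qquad(|\xi|\le c).
\]
For all $\xi$, Duhamel's formula gives $\|R_V(\xi)\|_1\le C\rk V\,r^{-n-1}|\xi|$. Integrate against $(4\pi t)^{-1/2}e^{-\xi^2/4t}d\xi$, and apply Lemma \ref{heat} to $\DD_0$. This yields
\[
|\Tr^\flat e^{-t\Delta^{(q)}_{\CC_V}}|\le C\rk V\big(\sqrt t\,e^{-c/r}+r^{-n-1}e^{-c/t}\big).
\]
So the part $t\le r$ of \eqref{int} is also $O(\rk V\,e^{-c/r})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
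Let $K=K_0\times I^M$. The homeomorphism $K_0\times I^\infty\cong X\times I^\infty$, composed with inclusions and projections, gives inverse homotopy equivalences $\kappa:K\to X$ and $\iota:X\to K$. For large $M$, uniform continuity shows that the homotopies have tracks of diameter $\le r$, measured in $X$ (through $\kappa$ for the homotopy on $K$). After a small perturbation, $\iota$ is Lipschitz.

Triangulate $K$ so that $\kappa$ maps the simplices to sets of diameter $\le r$. Place each simplex at the image of its barycenter. Then $C^*(K)$ is a finite module, and its twist by $V$ has torsion $\tau(X;V)$. Pulling back Whitney forms by $\iota$ gives a cochain map $f_K:C^*(K)\to\LL$ of propagation $\le Cr$.

We claim that a cocycle of $\Cone f_K$ supported in a set $Y$ has a primitive supported in the $Cr$-neighborhood of $Y$. By the sheaf argument of Section \ref{s3}, the forms with compact support in an open set of $X$ compute its $H_c^*$. The cochains supported in an open union of open simplices of $K$ compute its $H^*_c$. On these groups $f_K$ induces $\iota^*$. Moreover, $\iota^*$ and $\kappa^*$ are inverse to each other, up to enlarging the sets by $Cr$. Injectivity in this sense removes the component of the cocycle in $C^*(K)$. Surjectivity then removes the remaining closed form. This proves the claim.

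The same claim holds for the finite complex $\mathcal B=\Cone(f'f_K)$, since $f'$ is a homotopy equivalence of propagation $\le Cr$. We now construct a contraction $s$ of $\mathcal B$ by descending induction on the degree. For a basis vector $x$ placed at a point, $(1-s\partial)x$ is a cocycle supported near that point. Let $sx$ be a primitive supported nearby. On the summand $\im p_0$, do this for the vectors $p_0x$. Then $s$ has propagation $\le Cr$. Replacing $s$ by $s\partial s$, we have $s^2=0$, and so $(\partial+s)^2=1$.

The map $U=\partial+s:\mathcal B^{\rm even}\to\mathcal B^{\rm odd}$ and its inverse satisfy the assumptions of Lemma \ref{squeeze}. Here $F^0$ is the module on which $p_0$ acts, and $F^1$ is the sum of all the other terms of $\mathcal B$. By the multiplicativity of torsion \cite{Mil}, the corresponding function is
\[
\varphi_r(V)=\log T(\mathcal B_V)=\log\tau(G_V,f_V)-\log\tau(X;V).
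\]
Put $A(V)=\log T^\flat(X;V)-\log\tau^\flat(X;V)$. This function is additive and does not depend on $r$. By Lemma \ref{small},
\begin{equation}\label{anom}
|A(V)-\varphi_r^\flat(V)|\le C\rk V\,e^{-c/r}.
\end{equation}

Let $e=\rk E$ and $a_j=e^{-j}A(E^j)$. Letting $r\to0$ in \eqref{anom} and using Lemma \ref{squeeze}, we obtain $A(E^j(E-E')^{m+1})=0$ for all $j\ge0$. This says that the difference of order $m+1$ of the sequence $a_j$ vanishes. So $a_j$ is a polynomial in $j$.

Next fix one small $r$. By \eqref{twist}, $U_V$ and its inverse are bounded independently of $V$. Hence \eqref{anom} gives $|A(V)|\le C_r\rk V$, and the sequence $a_j$ is bounded. A bounded polynomial is constant. Therefore $A(E)=ea_1=ea_0=0$.
\end{proof}

\section{The case of curvature bounded below}\label{s6}

We use Perelman's theorems in the following form \cite{Kap}. Small balls in an Alexandrov space are homeomorphic to cones. If $X_i\to X$ with a uniform lower curvature bound and without collapse, then $X_i$ is homeomorphic to $X$ for large $i$. In the pointed case, a small ball of $X$ has open embeddings into $X_i$ that converge to the identity.

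\begin{proof}[Proof of Theorem \ref{t3}(1) and (2)]
Let $X\in\mathcal A(n,D,v)$. It has no boundary, by (S4). Let $X^*$ be the set of $(n,\delta)$-strained points, for a small $\delta$. This set is open and locally bi-Lipschitz to $\R^n$, and its complement has Hausdorff dimension at most $n-2$ \cite{BGP}. It carries a natural measurable Riemannian metric, whose volume is $\mathcal H^n$ \cite{OS}. This gives (S1). The Bishop and Bishop--Gromov inequalities give (S2).

For Riemannian manifolds, (S3) with a uniform constant is due to Grove and Petersen \cite{GP}. In general, suppose that $B(x_i,r_i)\subset X_i$ does not contract in $B(x_i,ir_i)$, where $ir_i\le1$. Rescale $X_i$ by $1/(ir_i)$. By (S2), a subsequence converges without collapse to a pointed Alexandrov space $(Y,y)$. Take $\rho<1/2$ so small that $B(y,\rho)$ is a cone. For large $i$, its image in the rescaled $X_i$ is contractible, contains $B(x_i,\rho/2)$, and lies in $B(x_i,1)$. This is a contradiction once $1/i<\rho/2$, and (1) follows.

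For oriented manifolds, (2) follows from (1) and Theorem \ref{t1}. Otherwise we pass to the orientation cover. It has diameter at most $4D$, and its spectrum contains that of the manifold.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}(3)]
Let $X_i\to X$ with $X_i\in\mathcal A(n,D,v)$. Volumes converge \cite{BGP}, so by stability $X$ belongs to the class. By Theorem \ref{t1}, the kernels have the same dimension for large $i$. It remains to treat the positive eigenvalues $\mu_j$ of $dd^*$ on $(q+1)$-forms.

We use the almost isometry theorem \cite[Theorem 9.8]{BGP}, with a diagonal argument. It gives connected open sets $O_i\subset X^*$ with $\Vol(X\setminus O_i)\to0$, and $(1+\epsilon_i)$-bi-Lipschitz embeddings $\Phi_i:O_i\to X_i$ converging to the identity, with $\epsilon_i\to0$. Orient $X_i$ so that $\Phi_i$ preserves the orientation.

We say that a bounded sequence of $L^2$ forms $u_i$ converges \emph{weakly} to $u$ if $\Phi_i^*u_i$, extended by zero, does. The convergence is \emph{strong} if moreover $\|u_i\|\to\|u\|$. Pairings of a weakly convergent sequence with a strongly convergent one pass to the limit.

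For $f$ Lipschitz on $X$, extend $f\circ\Phi_i^{-1}$ to $X_i$ with bounded Lipschitz norm. In this way each $\alpha\in\LL(X)$ has lifts $\alpha_i\in\LL(X_i)$ such that $\alpha_i\to\alpha$ and $d\alpha_i\to d\alpha$ strongly. Testing against these lifts shows that the graph of $d$ is closed under weak limits. The same holds for $d^*$, since $\LL$ is a core.

The numbers $\mu_j^{-1/2}$ are the singular values of the bilinear form
\[
(du,d\alpha)\mapsto\int u\wedge d\alpha
\]
on the closure of $d\LL^q\times d\LL^{n-q-1}$. Indeed, $d\LL^q$ is dense in $\im d$, and $\ker d$ is the annihilator of $d\LL^{n-q-1}$. So $\mu_j^{-1/2}$ is the supremum, over pairs of $j$-dimensional subspaces of $d\LL^q$ and $d\LL^{n-q-1}$, of the least singular value of the restricted form. Lifting such subspaces gives $\limsup\mu_j(X_i)\le\mu_j(X)$.

Conversely, let $u_i$ be exact eigenforms of norm one with bounded eigenvalues. Passing to a subsequence, the eigenvalues tend to some $\mu$, which is positive by Theorem \ref{t1}. Also $u_i\to u$ weakly, with $dd^*u=\mu u$. We show that the convergence is strong.

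Fix $r=r_k$, and apply \eqref{hom} on $X_i$. Along a subsequence, the points of $A_r\subset X_i$ converge. Their distance functions converge uniformly, and their differentials have length one almost everywhere. So these differentials converge strongly. The Whitney forms are then uniformly bounded and converge in measure. Hence, along a further subsequence, $w\ell u_i\to y$ strongly and $Hu_i\to z$ weakly, with $\|z\|\le Cr$ and $dz=u-y$. Taking the limit in
\[
1=(u_i,w\ell u_i)+(d^*u_i,Hu_i),
\]
we find
\[
1=(u,y)+O(r)=\|u\|^2-(d^*u,z)+O(r)=\|u\|^2+O(r).
\]
The implied constants do not depend on $r$. So $\|u\|=1$, and the convergence is strong. Thus orthonormal families of eigenforms converge to orthonormal families of eigenforms. This gives $\liminf\mu_j(X_i)\ge\mu_j(X)$.
\end{proof}

The hypothesis (S4) enters our argument through the duality \eqref{pd}. Without it, intersection cohomology must replace cohomology, as in \cite{Lo2}, and the dual forms of Lemma \ref{homotopy} would have to be unbounded. We have not proved this case, and we leave it as a conjecture.

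\begin{conj}
On every compact oriented Alexandrov space without boundary, the Laplacian on forms defined by the closure of $d|_\LL$ has compact resolvent. The identity of Theorem \ref{t2} holds with $\tau$ replaced by an intersection Reidemeister torsion.
\end{conj}

\section{Appendix A}

We prove the formula used in Lemma \ref{small}. Let $\Omega$ be a Hilbert complex of finite length with trace class heat operators. Let $G$ be a finite dimensional complex, and let $f:G\to\dom d$ be a cochain map inducing an isomorphism in cohomology. Put $b=\frac12\sum(-1)^qq\dim G^{q+1}$. Then, as $\varepsilon\to0$,
\[
\Theta_\varepsilon(\Cone f)-\Theta_\varepsilon(\Omega)=-\log\tau(G,f)+b\,\eta_\varepsilon(0)+o(1).
\]

For $\lambda>0$ we have $\eta_\varepsilon(\lambda)-\eta_\varepsilon(0)\to-\log\lambda$. So for finite dimensional $\Omega$ the formula is the multiplicativity of torsion \cite{Mil}.

In general, let $f_R$ be $f$ followed by the spectral projection of $\Delta$ for $[0,R]$. The cone of $f_R$ is the sum of a finite dimensional cone and the part of $\Omega$ above $R$. Hence the formula holds for $f_R$, and $\tau(G,f_R)=\tau(G,f)$. Moreover $\|f-f_R\|_1\to0$ as $R\to\infty$, because $G$ is finite dimensional.

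For large $R$, the Laplacians of the two cones have a common positive lower bound. The square roots of their eigenvalues in degree $q$ are the singular values of $\partial+\partial^*$ restricted to that degree. By the Lidskii--Mirsky inequality, these sequences differ in $\ell^1$ by at most $2\|f-f_R\|_1$. (To see this for unbounded operators, differentiate the singular values along the linear path.) Finally, $|\frac d{dx}\eta_\varepsilon(x^2)|\le2/x$. So $\Theta_\varepsilon(\Cone f_R)\to\Theta_\varepsilon(\Cone f)$ uniformly in $\varepsilon$, and the formula follows.

\end{document}
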